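# The Complexity of Termination in One-Counter Markov Decision Processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** A one-counter Markov decision process (OC-MDP) is a finite MDP whose transitions also update a non-negative counter. It terminates when the counter reaches 0. Brázdil, Brožek, Etessami, Kučera and Wojtczak showed that deciding whether the optimal termination probability is 1 takes polynomial time. Their work left three neighbouring problems unresolved, and we settle all three.

Comparing the optimal termination probability with 1/2 is undecidable. Deciding whether some strategy terminates almost surely in a selected set of states is EXPTIME-complete. Deciding whether the supremum probability of terminating in such a set is 1, which was not known to be decidable, is also EXPTIME-complete.

The lower bounds come from simulating Turing machines by value iteration in a way whose effect on the values has a closed form. The upper bound comes from a polynomial-time algorithm for a class of linear recurrence inequalities.

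## 1 Introduction

Adding one unbounded counter to a finite MDP gives a basic model of a controlled queue, a gambler's fortune, or an energy reserve. The algorithmic study of this model was begun in [5]. The two central objectives are *termination*, which asks to reach counter value 0, and *selective termination*, which asks to do so in one of a given set of states.

For termination, [5] decides in polynomial time whether the optimal probability is 1, and asks whether comparison with a rational threshold is decidable. For selective termination, optimal strategies may fail to exist, so there are two qualitative problems. The *almost-sure* problem asks whether some strategy succeeds with probability 1. It is shown in [5] to be PSPACE-hard and in EXPTIME. The *limit-sure* problem asks whether the supremum over all strategies is 1, and its decidability is left open there.

We prove the following.

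1. It is **undecidable** whether the maximal termination probability exceeds 1/2. The same holds for the minimal probability and for the other comparison relations, even with the states and rules fixed.
2. Almost-sure selective termination is **EXPTIME-complete**. This matches the algorithm of [5].
3. Limit-sure selective termination is **decidable and EXPTIME-complete**.

All three lower bounds use one construction. Value iteration can simulate a machine, but the simulation adds an offset to all values, and the offset depends on the whole computation. This prevents comparison with a constant. We let the maximum in each step range over tangents to a parabola, which makes the offsets telescope.

For the upper bound, we certify that values are below 1 by a bounded superharmonic function with a prescribed sign pattern. Such functions can be chosen to be exponential polynomials in the counter value, and Jensen's inequality lets us find their bases by binary search.

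We do not settle the threshold problem for the subclass of solvency games, or the approximation of selective termination values.

**Related work.** The strongest earlier evidence against deciding the threshold problem is due to Piribauer and Baier [14], who proved it as hard as the Positivity problem for linear recurrences. The decidability of Positivity is open. We borrow their device of starting from a random counter value. Termination values can be approximated [4], and threshold problems become decidable for certain classes of interval strategies [1]. Optimal strategies can be aperiodic already in solvency games [9].

Göller and Lohrey [8] proved the limit-sure problem PSPACE-hard, and both [8] and [14] list its decidability as open. With a stack in place of the counter, even the qualitative problems are undecidable [7].

Balaji et al. [2] proved that finding an optimal first action in a finite-horizon MDP is EXPTIME-complete. They represent signed numbers relative to a common offset, following Allender, Krebs and McKenzie, and so do we. Our telescoping sum is a relative of the classical expansion of a parabola into sawtooth functions (see, e.g., [15]). From [5] we take the encoding of counter values by residues modulo primes, and the idea of guessing one column of an ultimately periodic set. Linear programming over ordered fields of rational functions goes back to Jeroslow [10]. Our treatment of recurrence inequalities one base at a time is in the spirit of [6].

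## 2 Basic definitions

An **OC-MDP** has a finite set $Q$ of states, each *controlled* or *probabilistic*. It has *positive rules* in $Q\times\{-1,0,1\}\times Q$, used when the counter is positive, and *zero rules* in $Q\times\{0,1\}\times Q$, used when it is 0. Each state has rules of both kinds. A probabilistic state carries a positive rational distribution on its rules of each kind.

A *configuration* $q(n)$ consists of a state and a counter value $n\ge0$, called its *level*. A rule $(q,e,q')$ leads from $q(n)$ to $q'(n+e)$. A *strategy* chooses the rules in controlled states, and may use the history and randomization. For a set $W$ of configurations, its $n$-th *column* is $W_n=\{q: q(n)\in W\}$.

The objective $\mathit{NT}$ is to reach level 0. Given *final* states $F\subseteq Q$, the objective $\mathit{ST}$ is to reach a *target*, that is, a configuration $q(0)$ with $q\in F$. We may assume that targets are absorbing. The supremum probabilities of these objectives are $\mathit{Val}^{NT}$ and $\mathit{Val}^{ST}$. Following [5], $\mathit{ValOne}^{ST}$ is the set of configurations where $\mathit{Val}^{ST}=1$, and $\mathit{OptValOne}^{ST}$ is the set where some strategy achieves probability 1.

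A function $f$ on configurations is *superharmonic* at a controlled $c$ if $f(c)\ge f(c')$ for every successor $c'$. It is superharmonic at a probabilistic $c$ if $f(c)$ is at least the expectation of $f$ at the successor. The function $\mathit{Val}^{ST}$ is superharmonic everywhere. If $f$ is bounded and superharmonic outside a set $D$, then under every strategy its values along the run, stopped on entering $D$, form a supermartingale.

In constructions we describe compound moves, made of a choice, random branching and a counter update. They are implemented with auxiliary states, with the update last. All zero rules in these constructions are self-loops.

## 3 Quantitative Termination

**Theorem 1.** *For each ${\bowtie}\in\{<,\le,=,\ge,>\}$, it is undecidable, given an OC-MDP and a state $q$, whether $\mathit{Val}^{NT}(q(1))\bowtie\frac12$. The same holds for the infimum probability of termination. Both statements hold for a fixed set of states and rules, with only the probabilities as input.*

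A *queue machine* has a finite control and a non-empty queue of letters. In each step it removes the first letter. Depending deterministically on that letter and its state, it changes state and appends one or two letters. These are the clockwise Turing machines of Neary and Woods, and they simulate deterministic Turing machines with polynomial slowdown [13]. We let the machine stay in its accepting or rejecting state forever once it gets there. Put $\varepsilon_n=1$ if the state at time $n$ is accepting, $\varepsilon_n=-1$ if it is rejecting, and $\varepsilon_n=0$ otherwise.

A *table* consists of a finite index set $J\ni0$, a finite set of actions, and a rational distribution $P_{j,\alpha}$ on $J$ for each index $j$ and action $\alpha$. Given $y_0\in[0,1]^J$, value iteration produces
$$y_{n+1}(j)=\max_\alpha P_{j,\alpha}\cdot y_n,\qquad c_n=y_n(0).$$
So $c_n$ is the best probability of winning the game that starts at index 0, lasts $n$ steps, and is won with probability $y_0(j)$ if it ends at $j$. The next lemma is proved in Appendix A.

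**Lemma 2.** *Fix a queue machine, $\mu\in\{\frac14,1\}$, and a rational $\theta\in(0,1)$. There are a table, an integer $B\ge2$ and a rational $b>0$ with the following property. From an input word one can compute in polynomial time a rational vector $y_0$, with entries within $\frac12\min(\theta,1-\theta)$ of $\theta$, such that for all $n$*
$$c_0+\sum_{i<n}\mu^{i+1}(c_{i+1}-c_i)=\theta+b\Big(\sum_{i<n}B^{-2i}\varepsilon_i-B^{-2n}x_n^2\Big),\tag{1}$$
*where the $x_n$ are real numbers with $x_n^2\le B$.*

*Proof of Theorem 1.* Apply Lemma 2 to a universal machine, with $\mu=\frac14$ and $\theta=\frac34$. Then $\frac12<y_0(j)<1$. Build the following OC-MDP.

- The state $\mathit{sink}$ increments forever.
- The state $\mathit{go}$ either increments and stays, or moves to $e_0$, each with probability $\frac12$.
- In state $e_j$, for $j\in J$, with probability $\frac12$ the controller picks $\alpha$, and the run decrements and moves to $e_{j'}$ with $j'$ drawn from $P_{j,\alpha}$. With probability $y_0(j)-\frac12$ the run decrements and moves to $\mathit{sink}$. Otherwise it moves to $\mathit{sink}$ without decrementing.

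At level 1 every decrement terminates, so $e_j(1)$ has value $y_0(j)$. At higher levels only the first branch can terminate. By induction, $e_j(n+1)$ has value $2^{-n}y_n(j)$. Summation by parts and (1) give
$$\mathit{Val}^{NT}(\mathit{go}(1))=\frac12\sum_{n\ge0}4^{-n}c_n=\frac23\Big(c_0+\sum_{i\ge0}4^{-i-1}(c_{i+1}-c_i)\Big)=\frac12+\frac{2b}3\sum_{i\ge0}B^{-2i}\varepsilon_i .$$
This is above, below or equal to $\frac12$ according as the machine accepts, rejects or does neither. Each of these is undecidable.

For the infimum, start from $2\theta-y_0$. Its iterates with $\min$ in place of $\max$ are $2\theta-y_n$, so only the sign of the last sum changes. ∎

Now take $\mu=1$, and suppose the machine accepts or rejects by time $\tau$. With $\Delta=bB^{-2\tau}/2$, equation (1) gives, for all $n>\tau$,
$$c_n\ge\theta+\Delta\ \text{ if it accepts},\qquad c_n\le\theta-\Delta\ \text{ if it rejects}.\tag{2}$$

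This also answers a question in [2]. With rewards $P_{j,\alpha}\cdot y_0-y_0(j)$, the optimal $n$-step reward from index 0 is $c_n-c_0$. So the threshold problem for finite-horizon MDPs, with the horizon in binary, is EXPTIME-hard.

## 4 Qualitative Selective Termination

**Theorem 3.** *Membership in $\mathit{OptValOne}^{ST}$ and membership in $\mathit{ValOne}^{ST}$ are both EXPTIME-complete.*

The first problem is in EXPTIME by [5]. We prove the other three bounds. Proofs omitted from this section are in Appendix B.

**Proposition 4.** *Both problems are EXPTIME-hard, already for configurations of level 1.*

The reductions divide the levels into blocks of exponential length. To descend through a block, the controller must play the game of Lemma 2. In the almost-sure case, (2) determines the sign of the drift of a random walk on blocks. In the limit-sure case, it determines whether the chance of success decays more slowly with the level than an unavoidable risk does.

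The rest of the section computes $W^*=\mathit{ValOne}^{ST}$ in exponential time. Write $v=\mathit{Val}^{ST}$ and $N=2^{|Q|}$.

### 4.1 Reduction to Obstructions

**Lemma 5.** *There is $1\le\ell_0\le N$ such that $W^*_{n+\ell_0}=W^*_n$ for all $n\ge N$. There is also $\pi\ge1$ such that $v(q(n+k\pi))$ converges as $k\to\infty$, for all $q$ and $n$.*

Given $1\le\ell_0\le N$ and $X\subseteq Q$, put $M=N+(|Q|+1)\ell_0$. Consider the finite MDP on levels $0,\dots,M$, with level $M$ absorbing. Let $W$ be the set of configurations from which some strategy almost surely reaches a target or $X\times\{M\}$. If $W_{n+\ell_0}=W_n$ for $N\le n\le M-\ell_0$, extend $W$ periodically to all levels and call it a **candidate**. All candidates can be listed in exponential time.

The set $W^*$ is a candidate, with $X=W^*_M$. Indeed, on levels up to $M$, the function $v$ is the value of this finite MDP with terminal payoff $v$ on targets and on level $M$, and finite MDPs have optimal strategies. It therefore suffices to find a test that accepts $W^*$ and accepts only subsets of $W^*$.

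Fix a candidate $W$ and put $\ell=\ell_0\cdot|Q|!$. A *$W$-path* is a path of configurations that all lie in $W$.

**Lemma 6.**

1. *All successors of a probabilistic configuration of $W$ lie in $W$.*
2. *Let $c$ have level at most $N+\ell_0$, and let $n\ge M$. If there is a $W$-path from $c$ to $q(n)$, then for all $k\ge1$ there is one of length $O(k)$ from $c$ to $q(n+k\ell)$. The same holds for paths from $q(n)$ to $c$.*
3. *From each $c\in W$, $W$-paths lead to a target or to arbitrarily high levels.*

For $Y\subseteq W_N$, define two subsets of $W$:

- $Z_Y$ consists of the configurations reachable by a $W$-path from $Y\times\{N\}$.
- $P_Y$ consists of those from which a $W$-path leads to a target or to $(W_N\setminus Y)\times\{N\}$.

A *class* is a set $\{q(i+k\ell):k\ge0\}$ with $0\le i<\ell$. By periodicity and Lemma 6(2), each of $W$, $Z_Y$ and $P_Y$ either contains or avoids all sufficiently high configurations of a given class. In the first case we speak of a class *of* that set. The first case holds exactly when the class meets the set at some level $\ge M$. This is a reachability question for a one-counter automaton of exponential size, so it can be decided in exponential time.

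An **obstruction** for $W$ consists of a set $Y\subseteq W_N$, a class $\kappa$ of $W$, and a bounded function $f$ that tends to 0 along $\kappa$ and satisfies the following above some level:

- $f$ is superharmonic;
- on each class of $W$, $f$ is either everywhere positive or everywhere zero;
- $f$ is positive on $P_Y$ and zero on $Z_Y$.

**Lemma 7.** *The candidate $W^*$ has no obstruction.*

**Lemma 8.** *If $W\not\subseteq W^*$, there are $Y\subseteq W_N$, a class $\kappa$ of $W$, a number $a>0$ and a function $f$ with the following properties. Along every class $f$ converges, and along $\kappa$ its limit is 0. Above some level, $f$ is superharmonic, $f\ge0$ on $W$, $f=0$ on $Z_Y$, and $f(q(n))\ge a^n$ on $P_Y$.*

### 4.2 Reduction to Averaging Systems

An **averaging system** has finitely many unknown real sequences $h_s$, $s\in S$, and finitely many *rows*. A row is an inequality
$$t_0\ \ge\ p_1t_1+\dots+p_mt_m .$$
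The $p_i$ are positive rationals with sum 1. Each *term* $t_i$ is either the constant 0 or has the form $h_s(k+e)$ with $e\in\{-1,0,1\}$.

The *slack* of a row is its left side minus its right side, viewed as a sequence in $k$. A *solution* makes all slacks non-negative for large $k$. A row is *strict* for a solution if its slack is positive for all large $k$. The *rate* of a sequence $g$ is $\limsup_k\|g(k)\|^{1/k}$.

**Proposition 9.** *Given an averaging system, one can compute in polynomial time a set $E_\infty$ of rows such that:*

1. *some solution tends to 0, has zero slack on $E_\infty$, and is strict on all other rows;*
2. *for every solution whose slacks tend to 0, the slacks on $E_\infty$ have rate 0.*

*Proof of the upper bound in Theorem 3.* Fix $W$, $Y$ and a class $\kappa$ of $W$. Introduce one sequence per class, with $h_s(k)$ standing for $f(q(i+k\ell))$. Take the following rows:

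- those expressing superharmonicity at positive levels;
- $h_s(k)\ge0$ for each class $s$ of $W$;
- $0\ge h_s(k)$ for each class $s$ of $Z_Y$.

This is an averaging system of exponential size. By linear programming, find a solution $u$ that is constant in $k$, has $u_\kappa=0$, and has the largest possible set of strict rows. A largest set exists because solutions can be added. Apply Proposition 9 to the rows that are not strict for $u$.

*Reject* $W$ if, for some $Y$ and $\kappa$, the set $E_\infty$ contains none of the rows $h_s(k)\ge0$ with $s$ a class of $P_Y$.

Suppose $W$ is rejected. Adding $u$ to the solution from part 1 gives an obstruction, since the rows strict for $u$ have constant positive slack and the added solution tends to 0. By Lemma 7, $W^*$ is therefore not rejected.

Suppose $W\not\subseteq W^*$, and take $Y,\kappa,f$ from Lemma 8. The limits of $f$ form a constant solution that vanishes at $\kappa$. By the choice of $u$, the slack of $f$ tends to 0 on every row that is not strict for $u$. Since $f(q(n))\ge a^n$ on $P_Y$, part 2 shows that $W$ is rejected.

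Hence $W^*$ is the union of the candidates that are not rejected. There are exponentially many triples $(W,Y,\kappa)$, and each takes exponential time. ∎

### 4.3 Solving Averaging Systems

For a set $E$ of rows and $x\in\mathbb R^S$, the sequence $z^kx$ has slack $z^kA_E(z)x$. Here $A_E(z)$ is a matrix whose entries are rational combinations of $z^{-1},1,z$. Call $z\in(0,1)$ **balanced** for $E$ if $A_E(z)x\ge0$ implies $A_E(z)x=0$. Let $I_E$ be the set of balanced points.

The *critical points* are 0, 1, and the roots in $(0,1)$ of the non-zero minors of the matrix of the whole system. A *cell* is an open interval between consecutive critical points.

Each cell lies inside or outside $I_E$. To see this, restrict $A_E(z)$ to a maximal independent set of columns. The cone $A_E(z)x\ge0$ is then pointed. By Cramer's rule, the slack vectors of its extreme rays consist of signed minors. So balance depends only on the signs of the minors.

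**Lemma 10.** *The set $I_E$ is an interval. If $z$ is in its interior, then every solution of $E$ of the form $z^kx(k)$, with $x$ polynomial, has zero slack.*

**Lemma 11.** *Let $g=(g_\rho)_{\rho\in E}$ be the slack of a solution of $E$.*

1. *If $0<\gamma\le1$, $g(k)=o(\gamma^k)$, and all points just below $\gamma$ lie in $I_E$, then $g$ has rate less than $\gamma$.*
2. *Let $0<\gamma<1$ and let $g$ have rate at most $\gamma$. For each $\rho\in E$, either $g_\rho(k)=o(\gamma^k)$, or $\rho$ is strict for some solution $\gamma^kx(k)$ of $E$ with $x$ polynomial of degree at most $2|S|$.*

**Procedure Sweep.** Start with $\gamma=1$ and with $E$ the set of all rows. Repeat:

1. Pick a rational $z$ in the cell just below $\gamma$. Find a solution $z^kx$ of $E$ with the largest set of strict rows, and delete these rows from $E$.
2. Put $\gamma:=\inf I_E$. If $\gamma=0$, return $E_\infty=E$.
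3. Find a solution $\gamma^kx(k)$ of $E$, with $\deg x\le2|S|$, that has the largest set of strict rows. Delete these rows from $E$.

*Proof of Proposition 9.* After step 1, $z$ is balanced. Otherwise, adding to $x$ a small multiple of a witness would have made more rows strict. So $I_E$ contains the cell of $z$, and step 2 yields a critical point below $z$. By Lemma 10, $I_E$ contains the open interval between the new and the old $\gamma$.

If the new $\gamma$ is positive, the cell below it is not balanced. Hence step 3 or the next step 1 deletes a row, and the number of iterations is linear.

For part 1, add up all the solutions found. Their bases are less than 1 and strictly decreasing. On a deleted row, the earlier summands have zero slack, and the positive slack of the deleting summand dominates all later ones. On $E_\infty$ every summand has zero slack.

For part 2, fix a solution whose slacks tend to 0. We show that its slack on $E$ is $o(\gamma^k)$ at the start of each iteration. This holds initially. After step 1, Lemma 11(1) shows that its rate $r$ on $E$ is below the old $\gamma$.

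Suppose $r$ exceeds the new $\gamma$. Then $r$ is interior to $I_E$, so the slack is $o(r^k)$ by Lemmas 10 and 11(2). Lemma 11(1) now gives a rate below $r$, a contradiction. So $r$ is at most the new $\gamma$. If this is 0 we are done. Otherwise Lemma 11(2) restores the invariant after step 3.

Appendix B.5 shows that each step takes polynomial time. ∎

## A Proofs of Section 3

*Proof of Lemma 2.* Take the letters to be non-negative integers. For a word $w=a_0\cdots a_{L-1}$ put $\langle w\rangle=\sum_i a_iB^{-i}$.

For a machine configuration whose queue has length $L$, let $x=\langle\text{queue}\rangle$ and $t=B^{1-L}$. For each machine state $q$, let $s_q$ be 1 if $q$ is the current state and 0 otherwise. The *features* of the configuration are
$$1,\quad x,\quad t,\quad xt,\quad t^2,\quad (s_q)_q .$$
The constants in $O(\cdot)$ below depend only on the machine, not on $B$ or the input. All features are $O(1)$, and $x$ is within $O(1/B)$ of the first letter.

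**The actions.** An action is a pair $\alpha=(q,a)$ of a state and a letter. It is *right* for a configuration with state $q$ and first letter $a$. Let $w$ be the word that the machine appends on $(q,a)$, and put $\xi_\alpha=a-t\langle w\rangle/B$. If $\alpha$ is right, the next configuration has
$$x'=B(x-\xi_\alpha),\qquad t'=B^{1-|w|}t .$$
Multiplying out shows that each feature $\varphi$ of the next configuration is a linear form $F_{\varphi,\alpha}$ in the current features, with coefficients $O(B)$.

Let $\varepsilon(q)$ be $1$, $-1$ or $0$ according as $q$ is accepting, rejecting or neither. Define
$$G_\alpha=2\xi_\alpha x-\xi_\alpha^2-3(1-s_q)+\varepsilon(q)=x^2-(x-\xi_\alpha)^2-3(1-s_q)+\varepsilon(q).$$
The first expression is a linear form in the features, with coefficients $O(1)$. The second gives three cases.

- If $\alpha$ is right, then $G_\alpha=x^2-x'^2/B^2+\varepsilon(q)$.
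- If only the letter is wrong, then $G_\alpha\le x^2-1+O(1/B)+\varepsilon(q)$.
- If the state is wrong, then $G_\alpha\le x^2-2$.

So for large $B$ the right action maximizes $G_\alpha$, with a margin of at least $\frac12$.

**The table.** Let $J$ consist of the features, their negatives, and the zero function, which is the index 0. Put $F_{-\varphi,\alpha}=-F_{\varphi,\alpha}$ and $F_{0,\alpha}=0$.

Choose a rational $\eta>0$, independent of $B$, such that the coefficients of each $\eta G_\alpha$ have absolute sum at most $\frac12$. Put $r=1/(\mu B^2)$ and
$$L_{j,\alpha}=\eta G_\alpha+rF_{j,\alpha}.$$
The coefficients of $rF_{j,\alpha}$ are $O(1/B)$. We can therefore fix $B$ so large that $x^2\le B$ always, the coefficients of each $L_{j,\alpha}$ have absolute sum at most 1, and the right action maximizes $L_{j,\alpha}$ for every $j$ and every configuration.

If $\varphi$ has coefficient $\lambda$ in $L_{j,\alpha}$, let $P_{j,\alpha}$ give mass $|\lambda|$ to $\varphi$ or $-\varphi$, according to the sign of $\lambda$. The remaining mass goes to 0.

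**The iteration.** Write $j[n]$ for the value of $j\in J$ on the configuration at time $n$, and put $x_n=x[n]$. For a small rational constant $\delta>0$, put
$$b=\mu\delta\eta,\qquad c_0=\theta-bx_0^2,\qquad y_0(j)=c_0+\delta\,j[0].$$
This vector is computable in polynomial time, and it is as close to $\theta$ as required if $\delta$ is small.

We claim that $y_n(j)=c_n+\delta r^nj[n]$. Assume this for $n$, and let $\alpha_n$ be the right action at time $n$. Evaluating all forms at time $n$, we get
$$y_{n+1}(j)=c_n+\delta r^n\max_\alpha L_{j,\alpha}=c_n+\delta r^n\eta G_{\alpha_n}+\delta r^{n+1}j[n+1].$$
This proves the claim, and also gives
$$\mu^{n+1}(c_{n+1}-c_n)=bB^{-2n}\big(x_n^2-x_{n+1}^2/B^2+\varepsilon_n\big).$$
Summing yields (1). ∎

## B Proofs of Section 4

### B.1 Proof of Proposition 4

Fix a queue machine that decides an EXPTIME-complete language in time $\tau$, exponential in the input length. Apply Lemma 2 with $\mu=1$. The constants $\theta$ and $\beta$ are chosen below, separately for the two problems.

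In this subsection, $\ell$ is the product of the first $m$ primes, and $p$ ranges over these primes. Since $\ell\ge2^m$, a polynomial $m$ ensures that $\ell>\tau+1$, that $2^{-\ell}\le\Delta$, and that $\ell$ exceeds any prescribed constant. Put $V=c_{\ell-1}$, so that (2) applies to $V$.

Both reductions use the following states, where $r$ is a residue modulo $p$. To *test* means to move to $\mathit{check}_{p,0}$ for a uniformly random $p$.

- $\mathit{check}_{p,r}$: with probability $\beta$, decrement and move to $\mathit{check}_{p,r-1}$. Otherwise move to $\mathit{up}$.
- $\mathit{start}$: with probability $\frac14$, test. Otherwise decrement and move to $\mathit{play}_0$.
- $\mathit{play}_j$, for $j\in J$: the controller continues or stops.
  - To *continue*, it picks $\alpha$, $p$ and $r\ne0$. With probability $\frac12$ the run moves to $\mathit{check}_{p,r}$. Otherwise it decrements and moves to $\mathit{play}_{j'}$, with $j'$ drawn from $P_{j,\alpha}$.
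  - If it *stops*, the run moves to $\mathit{start}$ with probability $y_0(j)$ (a *win*), and otherwise to $\mathit{lose}$.
- $\mathit{up}$: the controller either increments and stays, or *leaves* as specified below.

The final states are all $\mathit{play}_j$ and all $\mathit{check}_{p,0}$.

Entering $\mathit{check}_{p,r}$ at level $n$ is a *claim* that $n\equiv r\pmod p$. The check reaches level 0 with probability $\beta^n$, and does so in a final state exactly when the claim is true. A strategy is *honest* if almost surely it makes only true claims.

An honest strategy enters $\mathit{start}$ only at multiples of $\ell$. It must stop at multiples of $\ell$, where every claim with $r\ne0$ is false. It cannot stop elsewhere, because $y_0(j)>0$. Conversely, the controller can always continue honestly at a level that is not a multiple of $\ell$.

From $\mathit{start}$, an honest run reaches the next lower multiple without entering a check with probability $\lambda=\frac32\,2^{-\ell}$. Conditioned on this, it plays the game of length $\ell-1$. So it wins with some probability $V'\le V$, and the controller can achieve $V'=V$.

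**The almost-sure problem.** Take $\theta=\frac29$ and $\beta=\frac18$. Complete the OC-MDP as follows.

- Leaving $\mathit{up}$ leads to $\mathit{start}$.
- $\mathit{lose}$ increments and moves to $\mathit{up}'$.
- In $\mathit{up}'$ the controller either increments and stays, or leaves to $\mathit{mid}$.
- $\mathit{mid}$ tests with probability $\frac12$. Otherwise it increments and moves to $\mathit{up}$.

We show that $\mathit{up}'(1)\in\mathit{OptValOne}^{ST}$ exactly when the machine accepts. A strategy succeeds almost surely if and only if it is honest and reaches level 0 almost surely.

To analyse honest strategies, let the counter range over $\mathbb Z$. A *round* lasts from one visit to $\mathit{start}$ to the next. The controller may leave $\mathit{up}$ or $\mathit{up}'$ only at a multiple of $\ell$. It *skips* if it increments there instead. The *score* $\Sigma$ of a round is its change of level divided by $\ell$, minus the number of skips. The law of $\Sigma$ depends only on $V'$, and does so affinely. Moreover $\Sigma\le1$, and $\Sigma$ has a geometric lower tail.

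A check entered $i<\ell$ levels below the beginning of the round gives expected score $-\sum_{k\ge1}8^{i-k\ell}=-8^i/(8^\ell-1)$. During the descent, such a check is entered with probability $\frac14$ for $i=0$ and $\frac34 2^{-i}$ for $0<i<\ell$. Together these checks contribute
$$-\frac{4^\ell-3}{4(8^\ell-1)}=\lambda\Big(-\frac16+O(4^{-\ell})\Big).$$
A win scores $-1$. A loss has expected score $\frac12-\frac1{2(8^\ell-1)}$. Therefore
$$\mathbb E\,\Sigma=\lambda\Big(-\frac16-V'+\frac{1-V'}2+O(4^{-\ell})\Big)=\lambda\Big(\frac32(\theta-V')+O(4^{-\ell})\Big).$$
The error term is smaller than $\Delta$ in absolute value.

Suppose the machine accepts. Play honestly, with $V'=V$ and without skipping. The scores are independent and identically distributed with negative mean, so level 0 is reached almost surely.

Suppose it rejects. Then $\mathbb E\,\Sigma>0$ for all $V'\in[0,V]$, so there is $t>0$ with $\mathbb E\,e^{-t\Sigma}\le1$ for all these $V'$. Under any honest strategy, $\exp(-t\cdot\text{total score})$ is a supermartingale. So the total score stays non-negative with probability at least $1-e^{-t}$.

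With probability at least $\frac12$, the run from $\mathit{up}'(1)$ climbs forever or begins its first round at a level $\ge2\ell$. In the latter case, it never reaches level 0 while the total score stays non-negative. A run that climbs forever does not terminate either. So no strategy succeeds almost surely.

**The limit-sure problem.** Take $\theta=\frac23$ and $\beta=\frac12$, and identify $\mathit{lose}$ with $\mathit{up}$. Leaving $\mathit{up}$ leads to $\mathit{start}$ or to a non-final state $\mathit{trap}$, each with probability $\frac12$. In $\mathit{trap}$ the run decrements and stays with probability $\frac12$, and otherwise moves to $\mathit{up}$. We show that $\mathit{up}(1)\in\mathit{ValOne}^{ST}$ exactly when the machine accepts.

Suppose it accepts, so $3V/2>1$. Fix $k$. Always leave $\mathit{up}$ at level $k\ell$, and play honestly with $V'=V$. Each attempt fails with probability $\frac12 2^{-k\ell}$ and succeeds with probability at least $\frac12 2^{-k\ell}(3V/2)^k$. Otherwise it returns to $\mathit{up}$ at a level $\le k\ell$. The overall probability of failure is thus at most $(3V/2)^{-k}$, which tends to 0.

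Suppose it rejects, so $3V/2<1$. Choose $H$ with $H\ge\frac14+\frac32(HV+\ell/2)$, and then choose $K$ sufficiently large. For a level $n$ with remainder $i$ modulo $\ell$, define $f$ by the following table.

| state $q$ | $2^nf(q(n))$ |
|---|---|
| $\mathit{up}$ | $0$ |
| $\mathit{trap}$ | $-K$ |
| $\mathit{check}_{p,r}$ | $1$ if $n\equiv r \pmod p$, otherwise $-K$ |
| $\mathit{play}_j$ | $Hy_i(j)+i/2$ |
| $\mathit{start}$ | $H$ if $i=0$, otherwise $0$ |

No compound move increases the expectation of $f$:

- Checks, the trap and climbing preserve it.
- Continuing with a true claim requires $i\ge1$. It gives at most $2^{-n}\big(\frac12+Hy_i(j)+\frac{i-1}2\big)$.
- Stopping gives $2^{-n}Hy_0(j)$ if $i=0$, and 0 otherwise.
- The move from $\mathit{start}$ with $i=0$ is covered by the choice of $H$.
- Every other move begins where $f\ge0$, and enters the trap or a false check with probability at least $1/(4m)$. Its expectation is negative for large $K$.

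The function $f$ is bounded, is positive on the finitely many targets, and vanishes at $\mathit{up}(1)$. By the supermartingale property, the probability of success is bounded away from 1. ∎

### B.2 Proofs of Lemmas 5 and 6

*Proof of Lemma 5.* For $x\in[0,1]^Q$, let $\Phi(x)(q)$ be the supremum expected payoff from $q(1)$, where a run earns $x(q')$ if it first reaches level 0 in state $q'$, and 0 if it never reaches level 0. A run from level $n+1$ must visit level $n$ before reaching a target. So the vectors $v_n=(v(q(n)))_q$ satisfy $v_{n+1}=\Phi(v_n)$.

We have $\Phi(x)(q)=1$ exactly when the first visit to level 0 can be made to lie in $\{q':x(q')=1\}$ with probability arbitrarily close to 1. Hence $W^*_n$ determines $W^*_{n+1}$. Two of $W^*_0,\dots,W^*_N$ coincide, which gives the first statement.

The map $\Phi$ is nonexpansive in the supremum norm. Every orbit of such a self-map of a compact subset of $\mathbb R^Q$ converges to a periodic orbit [12, Chapter 4]. This gives the second statement. ∎

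*Proof of Lemma 6.* Part 1 holds below level $M$ by the definition of $W$, and at the other levels by periodicity.

For part 2, consider the last visits of the path to the levels $N+j\ell_0$, for $1\le j\le|Q|+1$. Two of them have the same state. The segment between them rises by $d\ell_0$ with $1\le d\le|Q|$, and $d\ell_0$ divides $\ell$. From the beginning of this segment onward, the path stays above level $N$. So we can insert $k\ell/(d\ell_0)$ further copies of the segment and shift the rest of the path upward. For the other direction, apply the same argument to the reversed path.

For part 3, suppose first that $c$ has level at most $N+\ell_0$. An almost-surely winning strategy in the finite MDP stays in $W$. It yields a $W$-path to a target or to level $M$, and in the latter case part 2 applies.

Now suppose that the set reachable by $W$-paths from some $c\in W$ is finite and contains no target. By the first case it lies above level $N+\ell_0$. Shift it down by a multiple of $\ell_0$, so that its lowest level is in $(N,N+\ell_0]$. By periodicity, no $W$-path leaves the shifted set. This contradicts the first case. ∎

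### B.3 Proofs of Lemmas 7 and 8

Let $p_{\min}\le1$ be a positive lower bound on the probabilities of rules. Suppose $f$ is superharmonic at $c\in W$ and non-negative on the successors of $c$ in $W$. By Lemma 6(1),
$$f(c)\ge p_{\min}f(c')\quad\text{for each successor }c'\in W.\tag{3}$$

*Proof of Lemma 7.* Let $W=W^*$, and suppose $(Y,\kappa,f)$ is an obstruction. Choose $L>N+1$ such that its conditions hold on all levels $\ge L-1$, and call these levels *high*. Let $U$ be the set reachable by $W$-paths from the high zeros of $f$ in $W$.

We first show that $U$ contains no target and that $f$ vanishes on the high part of $U$. Take a $W$-path from a high zero $c$ to some $c'$. Since $c\notin P_Y$, the configuration $c'$ is not a target. Suppose $c'$ is high.

- If the path visits level $N$, it does so in $Y\times\{N\}$, again because $c\notin P_Y$. Then $c'\in Z_Y$, so $f(c')=0$.
- Otherwise, shift the path up by a multiple of $\ell$ until it lies above level $L$. This preserves the signs of $f$ at its endpoints, and (3) gives $f(c')=0$.

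Let $K\ge\sup|f|$, and let $\delta>0$ be a lower bound for $f$ on $W\setminus U$ at levels $L-1$ and $L$. Define $\tilde f=f$ above level $L$. On levels $\le L$, let $\tilde f$ be $0$ on $U$, $\delta$ on $W\setminus U$, and $-K$ outside $W$.

Let $D$ be the set of configurations of level $\le L$ outside $U$. It contains all targets. The function $\tilde f$ is superharmonic outside $D$:

- At a configuration outside $D$ of level $\ge L$, we have $\tilde f=f$, and $\tilde f\le f$ at its successors.
- At a configuration of $U$ below level $L$, every successor lies in $U$ or outside $W$, so $\tilde f\le0$ there.

Take $c\in W$ above level $L$, and a strategy that reaches a target from $c$ with probability at least $1-\epsilon$. The finitely many configurations of level $\le L$ outside $W^*$ have values at most $1-\delta_0$, for some $\delta_0>0$. So the run visits one of them with probability at most $\epsilon/\delta_0$.

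Thus the run first enters $D$ in $W\setminus U$ with probability at least $1-\epsilon-\epsilon/\delta_0$. Applying the supermartingale property and letting $\epsilon\to0$ gives $f(c)\ge\delta$. This contradicts $f\to0$ along $\kappa$. ∎

*Proof of Lemma 8.* Put $f_0=v-\inf_Wv$. This function is superharmonic and non-negative on $W$. It is positive on targets, since $W\not\subseteq W^*$.

Its lower limit on $W$, as the level tends to infinity, is 0. Otherwise its infimum 0 would be attained at some $c\in W$. By (3) and Lemma 6(3), $f_0$ would then vanish at a target or at arbitrarily high levels of $W$, a contradiction. So the lower limit is 0 along some class $\kappa$ of $W$.

Let $Y=\{q\in W_N:f_0(q(N))=0\}$. By (3), $f_0=0$ on $Z_Y$. By Lemma 6(2), each high $q(n)\in P_Y$ has a $W$-path of length $O(n)$ to one of finitely many configurations where $f_0>0$. So (3) gives $a\in(0,1)$ with $f_0(q(n))\ge a^n$ on the high part of $P_Y$.

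Finally, take $\pi$ from Lemma 5 and put
$$f(q(n))=\min_{0\le k<\pi}f_0(q(n+k\ell)).$$
Shifts and minima preserve superharmonicity at positive levels. The other properties above are preserved too, after decreasing $a$. The set of residues $n+k\ell \bmod\pi$, for $0\le k<\pi$, depends only on $n\bmod\ell$. Hence $f$ converges along every class, and its limit along $\kappa$ is 0. ∎

### B.4 Proofs of Lemmas 10 and 11

*Proof of Lemma 10.* Let $z_1<z<z_2$ with $z_1,z_2\in I_E$, and let $h(k)=z^kx$ be a solution of $E$. We claim that in each row all terms are equal. This implies $z\in I_E$.

Write $z_1=z^{\nu_1}$ and $z_2=z^{\nu_2}$, so that $\nu_1>1>\nu_2>0$. By Jensen's inequality, applying a concave non-decreasing function that fixes 0 to all entries of a solution gives another solution.

Apply $\psi_1(t)=-\max(-t,0)^{\nu_1}$. The result is $z_1^k\psi_1(x)$, so it has zero slack. In a row with a negative term, both inequalities in
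$$\psi_1(t_0)\ge\psi_1\Big(\sum p_it_i\Big)\ge\sum p_i\psi_1(t_i)$$
are then equalities between negative numbers. As $\psi_1$ is strictly increasing and strictly concave on the negative reals, all terms of that row are equal.

It follows that $\max(h,0)$ is a solution. Apply $t\mapsto t^{\nu_2}$ to it. The result has base $z_2$ and hence zero slack. Strict monotonicity and strict concavity on $[0,\infty)$ force the terms of each remaining row to be equal. This proves the claim.

Now let $z^kx(k)$ be a solution of degree $d$, with leading coefficient $\bar x$. Then $z^k\bar x$ is a solution. By the claim, $\psi(z^k\bar x)$ has zero slack for *every* function $\psi$ with $\psi(0)=0$.

Take $\psi(t)=t(\log_z|t|)^d$ for $t\ne0$. Then $\psi(z^k\bar x)$ is $z^k$ times a polynomial of degree $d$ with leading coefficient $\bar x$. Subtracting it lowers the degree and preserves the slack. Induction on $d$ finishes the proof. ∎

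Below, $\sigma$ is the shift $(\sigma h)(k)=h(k+1)$, and $A=A_E$. A sequence $h$ thus has slack $g=A(\sigma)h$. We use the fact that linear programming duality and the theorems of the alternative hold over every ordered field.

*Proof of Lemma 11(1).* Order $\mathbb R(z)$ by the sign just below $\gamma$. Over this field there is no $x$ with $Ax\ge0$ and $Ax\ne0$, because evaluating it just below $\gamma$ would contradict balance. By Stiemke's theorem, there is a row vector $y$ with all entries positive and $yA=0$. We may take its entries to be polynomials, and then $y(\sigma)g=0$.

Replace $g(k)$ by $\gamma^{-k}g(k)$ and $y(z)$ by $y(\gamma z)$. For large $k$ we now have
$$\sum_\rho(1-\sigma)^{e_\rho}u_\rho(\sigma)\,g_\rho=0,\qquad g_\rho\ge0,\quad g_\rho\to0,\tag{4}$$
with integers $e_\rho\ge0$ and polynomials $u_\rho$ such that $u_\rho(1)>0$. We show by induction on $\max_\rho e_\rho$ that (4) forces exponential decay.

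Since $1-z$ divides $u_\rho(z)-u_\rho(1)$, relation (4) has the form $\sum_{e_\rho=0}u_\rho(1)g_\rho=(1-\sigma)w$. Here $w(k)$ is a fixed linear combination of the entries of $g(k),\dots,g(k+d-1)$, for some $d$. As $w\to0$, summing gives
$$\sum_{e_\rho=0}u_\rho(1)\sum_{j\ge k}g_\rho(j)=w(k).\tag{5}$$
In particular, the tail sums on the left are finite.

Suppose all $e_\rho$ are 0. By (5), $T(k)=\sum_\rho\sum_{j\ge k}g_\rho(j)$ satisfies $T(k)\le C\,(T(k)-T(k+d))$ for some constant $C>1$. So $T$ decays exponentially.

Otherwise, replace each $g_\rho$ with $e_\rho=0$ by its tail sum $\hat g_\rho$. We have $\hat g_\rho\ge g_\rho$, $\hat g_\rho\to0$ and $g_\rho=(1-\sigma)\hat g_\rho$. Every summand of (4) now has a factor $1-\sigma$. This factor can be cancelled, because a constant sequence that tends to 0 is 0. We obtain a relation of the form (4) with a smaller maximal exponent. ∎

*Proof of Lemma 11(2).* After a shift, assume $h(k)$ is defined for $k\ge0$ and $g(k)\ge0$ for $k\ge1$. The series $G(z)=\sum_{k\ge1}g(k)z^{-k}$ converges and is non-negative for $z>\gamma$. As formal series,
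$$G=A(z)\sum_{k\ge0}h(k)z^{-k}+b(z),$$
where $b$ is a vector of Laurent polynomials. Clearing denominators, we see that for every row vector $y$ over $\mathbb R(z)$,
$$yA=0\quad\Longrightarrow\quad y(z)G(z)=y(z)b(z)\ \text{ for }z\text{ just above }\gamma.\tag{6}$$

Order $\mathbb R(z)$ by the sign just above $\gamma$. Over this field, maximize $w_\rho$ subject to $w=Ax+b\ge0$. We may restrict $x$ to a maximal independent set of columns. The program is feasible. Otherwise Farkas' lemma would give $y\ge0$ with $yA=0$ and $yb<0$, contrary to (6).

Suppose the maximum exists and has no pole at $\gamma$. By duality it equals $yb$ for some $y\ge0$ with $y_\rho\ge1$ and $yA=0$. By (6), $G_\rho(z)\le y(z)b(z)$, which stays bounded as $z\downarrow\gamma$. So $\sum_kg_\rho(k)\gamma^{-k}$ converges, and $g_\rho(k)=o(\gamma^k)$.

In the other cases we find $x$, with poles at $\gamma$ of order at most $2|S|+1$, and $w\ge0$ such that $w-Ax$ has no pole at $\gamma$ while $w_\rho$ has one. Note that a non-zero minor of $A$ vanishes at $\gamma$ to order at most $2|S|$.

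- If the maximum exists and has a pole, take an optimal vertex. Cramer's rule bounds the order of the poles of $x$.
- If the program is unbounded, the cone $Ax\ge0$ has an extreme ray with $(Ax)_\rho>0$. It has a generator whose entries are signed minors, and for which $(Ax)_\rho$ is a signed minor. Divide this generator by $(z-\gamma)^{2|S|+1}$ and put $w=Ax$.

Define $h'(k)=\operatorname{Res}_{z=\gamma}z^kx(z)$. Since $\operatorname{Res}_{z=\gamma}z^k(z-\gamma)^{-j-1}=\binom kj\gamma^{k-j}$, this is $\gamma^k$ times a polynomial of degree at most $2|S|$. Its slack is $\operatorname{Res}_{z=\gamma}z^kw(z)$.

In a row where $w$ has no pole, this slack is zero. In a row where $w$ has a pole, the leading Laurent coefficient is positive because $w\ge0$, so the slack is eventually positive. Thus $h'$ is a solution for which $\rho$ is strict. ∎

### B.5 Running time of Sweep

We use two published algorithms. Linear programs over a real number field can be solved in time polynomial in their encoding length and the degree of the field [3]. The minimal polynomial of an algebraic number can be recovered in polynomial time from an approximation whose precision is polynomial in given bounds on its degree and logarithmic height [11].

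All minors have polynomial degree and coefficients of polynomial length. By the root separation bound, applied to products of two minors, distinct critical points differ by at least $2^{-\mathrm{poly}}$. So step 1 can use a rational $z$ of polynomial length. It solves one linear program per row and adds the results.

In step 2, $I_E$ is an interval containing the known point $z$. Membership of a rational point in $I_E$ is tested by linear programming. Binary search approximates the critical point $\inf I_E$, and [11] recovers it exactly.

In step 3, each slack is $\gamma^k$ times a polynomial whose coefficients are linear in those of $x$. Maintain for each row a bound $d_\rho$ on the degree of this polynomial, valid for all solutions. Initially $d_\rho=2|S|$, and $d_\rho=-1$ means zero slack.

Consider the linear constraints over $\mathbb Q(\gamma)$ saying that, in each row $\rho$, the coefficients above degree $d_\rho$ vanish and the coefficient of degree $d_\rho$ is non-negative. Every solution satisfies them. If they force the coefficient of degree $d_\rho\ge0$ in some row $\rho$ to vanish, decrease $d_\rho$ and repeat.

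After polynomially many linear programs no further decrease is possible. For each row with $d_\rho\ge0$, take a feasible point that makes its coefficient of degree $d_\rho$ positive, and add these points. The sum is a solution that is strict on all these rows. On the other rows every solution has zero slack. So the sum has the largest set of strict rows. ∎

## References

1. M. Ajdarów, J. C. A. Main, P. Novotný, M. Randour. Taming infinity one chunk at a time: concisely represented strategies in one-counter MDPs. ICALP 2025.
2. N. Balaji, S. Kiefer, P. Novotný, G. A. Pérez, M. Shirmohammadi. On the complexity of value iteration. ICALP 2019.
3. P. A. Beling. Exact algorithms for linear programming over algebraic extensions. *Algorithmica* 31, 2001.
4. T. Brázdil, V. Brožek, K. Etessami, A. Kučera. Approximating the termination value of one-counter MDPs and stochastic games. *Information and Computation* 222, 2013.
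5. T. Brázdil, V. Brožek, K. Etessami, A. Kučera, D. Wojtczak. One-counter Markov decision processes. SODA 2010. arXiv:0904.2511.
6. M. Einsiedler, R. Mouat, S. Tuncel. When does a submodule of $(\mathbb R[x_1,\dots,x_k])^n$ contain a positive element? *Monatshefte für Mathematik* 140, 2003.
7. K. Etessami, M. Yannakakis. Recursive Markov decision processes and recursive stochastic games. ICALP 2005.
8. S. Göller, M. Lohrey. Branching-time model checking of one-counter processes. STACS 2010.
9. Q. Guilmant, F. Luca, R. Mayr, J. Ouaknine, J. Worrell. On periodic and aperiodic optimal strategies in solvency games. arXiv:2609.19438, 2026.
10. R. G. Jeroslow. Asymptotic linear programming. *Operations Research* 21, 1973.
11. R. Kannan, A. K. Lenstra, L. Lovász. Polynomial factorization and nonrandomness of bits of algebraic and some transcendental numbers. *Mathematics of Computation* 50, 1988.
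12. B. Lemmens, R. Nussbaum. *Nonlinear Perron–Frobenius Theory*. Cambridge University Press, 2012.
13. T. Neary, D. Woods. P-completeness of cellular automaton Rule 110. ICALP 2006.
14. J. Piribauer, C. Baier. Positivity-hardness results on Markov decision processes. *TheoretiCS*, 2024, article 9.
15. D. Yarotsky. Error bounds for approximations with deep ReLU networks. *Neural Networks* 94, 2017.
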